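\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}

\title[Quasi-projectivity via the Cartier operator]{Quasi-projectivity of Moduli of Stable Varieties via the Cartier Operator}
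\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that separated finite type moduli spaces of stable varieties are quasi-projective in every dimension and every positive characteristic. In particular, proper ones are projective, also in mixed characteristic. The proof shows that a truncation of the canonical ring becomes GIT stable once it is equipped with tensors built from the Cartier operator. It uses no resolution of singularities, Minimal Model Program or stable reduction. We also show that in characteristic two the usual polarizations need not be ample, and that stable threefolds of volume one are unbounded.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, stable varieties of fixed dimension and volume have a projective moduli space \cite{Kol23b}. One first proves that this space is proper, by stable reduction, and then that it is projective, by Hodge theory. Neither step is available in characteristic $p$. Chung \cite{Chu24} formulated a stable reduction conjecture and derived it, for $p$ large compared with the volume, from two conjectures of the Minimal Model Program. For surfaces this gives a projective moduli space in large characteristic. In higher dimensions the conjecture is open. Moreover, Koll\'ar \cite{Kol23a} showed that the limits it predicts can fail to be $S_2$, so the usual moduli functor is not proper.

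In this note we construct an ample line bundle on the moduli space without knowing that it is proper. In view of Koll\'ar's examples we allow \emph{weakly stable} varieties, which become stable after a finite universal homeomorphism that is an isomorphism in codimension one. A family $f\colon X\to\M$ of such varieties comes with a pluricanonical line bundle $L$ (Definition \ref{family}). We write $\lambda$ for the leading Knudsen--Mumford coefficient of $\det f_*L^m$. Up to a positive multiple it is the CM line bundle.

\begin{theorem}\label{main}
Let $\M$ be an algebraic stack of finite type over an algebraically closed field $k$ of characteristic $p>0$. Let $(f\colon X\to\M,L)$ be a weakly stable family of relative dimension $n$ and Hilbert polynomial $h$, with $L$ sufficiently ample. For every integer $N\ge 2^n(h(1)+1)$ there is a morphism $\varphi\colon\M\to Z$ to a quasi-projective $k$-scheme such that

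$(1)$ a positive power of $\A_N:=\lambda^{N}\otimes(\det f_*L)^{-1}$ is the pullback of an ample line bundle on $Z$, and

$(2)$ if $t,t'\in\M(k)$ and $\varphi(t)=\varphi(t')$, then $X_t\simeq X_{t'}$.
\end{theorem}

We call $\M$ a \emph{moduli stack of weakly stable varieties} if it is of finite type, has finite diagonal, and carries a weakly stable family in which each variety occurs over only finitely many isomorphism classes of geometric points. Such a stack has a separated coarse moduli space \cite{KeM97}. Examples are the separated algebraic substacks of finite type of the stack of stable varieties, with either Koll\'ar's or Viehweg's definition of families.

\begin{corollary}[Quasi-projectivity]\label{qp}
Over an algebraically closed field of positive characteristic, the coarse space of every moduli stack of weakly stable varieties is a quasi-projective scheme. It is polarized by a power of $\A_N$.
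\end{corollary}

The bound on $N$ does not involve $p$, so we also obtain a statement in mixed characteristic:

\begin{corollary}[Projectivity]\label{proj}
Let $\M$ be a proper moduli stack of weakly stable varieties over a finitely generated ring, or over an algebraically closed field of positive characteristic. Then its coarse space is projective.
\end{corollary}

Thus the passage from properness to projectivity in \cite[Theorem 1.3]{Chu24} is valid in all dimensions and characteristics.

The negative exponent in $\A_N$ may look surprising. In characteristic zero the bundles $f_*L^m$ are nef and their determinants are ample for sufficiently divisible $m$ \cite{Kol90,Fuj18}, and $\lambda$ is ample \cite{PX17}. There the finite type hypothesis also follows from fixing the volume \cite{HMX18}. All of these statements fail in characteristic two:

\begin{theorem}\label{two}
Let $k$ be algebraically closed of characteristic $2$. For every $a\ge2$ there is a family $f\colon X\to\PP^1$ of stable threefolds, with $L=\omega^{[2]}_{X/\PP^1}$ invertible, such that

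$(1)$ every fibre has $K_{X_t}^3=1$ and $\chi(\OO_{X_t})=6+\frac52a(a+1)$,

$(2)$ each fibre is isomorphic to only finitely many others, and

$(3)$ $\deg\lambda=0$, and $\deg f_*L^m<0$ for all $m\gg0$.

\noindent In particular, stable threefolds of volume one over $k$ are unbounded.
\end{theorem}

\begin{remark}
We do not prove the stable reduction conjecture. Corollary \ref{qp} provides projective compactifications, but we make no claim that their boundary points parametrize stable varieties. In mixed characteristic we treat only proper moduli spaces.
\end{remark}

\emph{Previous results.} Moduli spaces of stable curves and of canonical models of surfaces were constructed as GIT quotients by Mumford \cite{Mum77} and Gieseker \cite{Gie77}. In characteristic zero, Viehweg \cite{Vie95} proved quasi-projectivity for canonically polarized manifolds. Koll\'ar's criterion \cite{Kol90} and Fujino's semipositivity theorem \cite{Fuj18} then gave projectivity for stable varieties. In positive characteristic the closest results are Patakfalvi's. He proved that proper moduli spaces are projective when the varieties are sharply $F$-pure of index prime to $p$ \cite{Pat14}, and when they are surfaces and $p>5$ \cite{Pat17}. Both proofs need properness, and both rest on the nefness of $f_*L^m$. By Theorem \ref{two}, this approach cannot cover all stable varieties. Classical GIT cannot either, because stable varieties need not be asymptotically Chow semistable \cite{WX14}. The singularities in Theorem \ref{two} are inseparable nodes, whose gluing theory is due to Posva \cite{Pos24}.

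We now explain the proof of Theorem \ref{main}. Put $R_m=H^0(X_t,L_t^m)$. The multiplication maps among $R_1,\dots,R_{2M}$ form a point in a representation of $\prod_m\GL(R_m)$, as in the work of Behrend--Noohi \cite{BN18}. A one-parameter subgroup under which this point has a limit defines a multiplicative filtration. To prove stability, one has to show that negative weights on $R_1$ do not propagate to $R_{2M}$. Multiplication alone cannot prevent this.

The Cartier operator can. It sends a $(1+pj)$-canonical form to a $(1+j)$-canonical form, and it is $p^{-1}$-linear. So it divides the degree of homogeneity by $p$, while it divides the canonical weight by slightly less than $p$. We alternate it with multiplication, and show that for log canonical singularities these small gains accumulate: for every $\e>0$,
\[
\begin{gathered}
\text{almost all of $R_M$ is spanned by natural expressions in elements}\\
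\text{of $R_1$ that are homogeneous of degree at most $\e M$.}
\end{gathered}
\]
This is Theorem \ref{cheap} together with Corollary \ref{uniform}. We add these expressions to the representation. The negative weights on $R_{2M}$ then become negligible, and the Hilbert--Mumford criterion applies.

The use of Frobenius traces to obtain positivity comes from \cite{Pat14}. The proof of Theorem \ref{cheap} draws on Canton's description of log discrepancies of real valuations by $p^{-e}$-linear maps \cite{Can17}, and on Temkin's K\"ahler seminorm \cite{Tem16}. We prove directly the comparison with divisorial valuations that we need.

\emph{Structure of the note.} Section 2 introduces weakly stable families and expressions. Section 3 proves the results stated above. Four auxiliary lemmas are proved in the Appendix.

\section{Terminology}

We follow \cite{Kol13} for singularities of pairs. Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$. A \emph{variety} is reduced, connected and of pure dimension $n\ge1$; it may be reducible. We write $X^\circ$ for the smooth locus of a variety or of a morphism. A \emph{stable variety} is a projective semi-log canonical variety with ample canonical divisor. Log canonicity is a condition on all divisors over a variety, and no resolution is assumed to exist.

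For a function field $K$ of dimension $n$ over $k$, put $\omega_K=\Omega^n_{K/k}$. A form $s\in\omega_K^{j}$ with $j\ge1$ has \emph{log poles} if it has a pole of order at most $j$ along every prime divisor on every normal model of $K$. Pluricanonical sections on a stable variety have log poles on each component, by the definition of semi-log canonical.

\begin{definition}\label{family}
A projective variety $X$ is \emph{weakly stable} if there is a finite universal homeomorphism $X^+\to X$ from a stable variety which is an isomorphism outside a subset of codimension two. Then $X^+$ is the $S_2$-hull of $X$.

A \emph{weakly stable family} consists of a flat projective morphism $f\colon X\to\M$ with weakly stable geometric fibres, a line bundle $L$ on $X$, an integer $r\ge1$, and an isomorphism $L|_{X^\circ}\simeq\omega^{r}_{X^\circ/\M}$. On each geometric fibre, this isomorphism is required to identify the pullback of $L_t$ to $X_t^+$ with $\omega^{[r]}_{X_t^+}$.
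\end{definition}

We write $R=\bigoplus_{m\ge0}R_m$ for the section ring of $L_t$ when the fibre is understood. We call $L$ \emph{sufficiently ample} if, on all geometric fibres, $H^i(X_t,L_t^m)=0$ for $i,m\ge1$ and $R$ is generated by $R_1$ with quadratic relations. Over a base of finite type, every large power of $L$ has this property, and we assume it from now on. The sheaves $V_m=f_*L^m$, $m\ge1$, are then vector bundles whose formation commutes with base change. Working on one connected component of the base at a time, we denote the rank of $V_m$ by $h(m)$.

By \cite[Theorem 4]{KnM76} there are functorial line bundles $\lambda_0,\dots,\lambda_{n+1}$ with
\begin{equation}\label{KM}
\det V_m=\sum_{i=0}^{n+1}\binom mi\lambda_i\quad\text{in }\Pic(\M)\otimes\QQ\quad\text{for all }m\ge1.
\end{equation}
We put $\lambda=\lambda_{n+1}$.

On a smooth scheme over a perfect ring of characteristic $p$, let $C\colon\omega\to\omega$ be the Cartier operator, that is, the trace of Frobenius. It fixes the forms $\dlog x_1\wedge\dots\wedge\dlog x_n$. The rule $C(\eta b^p)=C(\eta)b$ extends it to additive maps
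\[
C\colon\omega^{1+pj}\longrightarrow\omega^{1+j},\qquad j\in\ZZ.
\]
For sections $z_0,\dots,z_n$ of $L$, the \emph{Jacobian}
\[
J(z_0,\dots,z_n)=z_0^{n+1}\,d(z_1/z_0)\wedge\dots\wedge d(z_n/z_0)
\]
is multilinear in the $z_i$ and is a regular section of $\omega\otimes L^{n+1}$ on $X^\circ$.

\begin{definition}\label{expr}
An \emph{expression} is a formula in finitely many variables, built by the following rules. Each expression has a \emph{weight} in $\ZZ$ and a \emph{degree} in $\ZZ[1/p]$.

$(1)$ A variable is an expression of weight $r$ and degree $1$.

$(2)$ The Jacobian of $n+1$ variables is an expression of weight $(n+1)r+1$ and degree $n+1$.

$(3)$ A finite product of expressions, possibly empty, is an expression. Weights and degrees add.

$(4)$ If $\Phi$ has weight $1+pj$ and degree $\delta$, then $C(\Phi)$ is an expression of weight $1+j$ and degree $\delta/p$.

Substituting elements of $R_1$ for the variables in an expression of weight $j$ gives a section of $\omega^j$ on $X_t^\circ$, called a \emph{value} of the expression. An expression of weight $rm$ is \emph{admissible} for a family if all its values on all geometric fibres lie in $R_m$.
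\end{definition}

Multiplying all inputs by a scalar $u$ multiplies the value of $\Phi$ by $u^{\deg\Phi}$. Variables are admissible, and so are products of admissible expressions.

\section{Proofs}

We start with a statement about a single variety. This is the only place where log canonicity is used.

\begin{theorem}\label{cheap}
Let $(X,L)$ be a weakly stable variety over $k$. Let $c\in R$ be a homogeneous non-zero-divisor of positive degree such that $U=\{c\ne0\}$ is smooth. Let $s\in cR$ be homogeneous and let $\e>0$. Then for all $l\gg0$, the section $s^l$ is a linear combination of values of expressions of degree at most $\e l$.
\end{theorem}

The proof relies on the following bound for real valuations.

\begin{proposition}\label{val}
Let $K$ be a function field of dimension $n$ over $k$, with a non-archimedean absolute value that is trivial on $k$. Give the line $\omega_K$ a norm such that $|C\eta|^p\le|\eta|$ for all $\eta\in\omega_K$, and give its powers the induced norms. If $s\in\omega_K^j$ has log poles, then $|s|\le1$.
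\end{proposition}

\begin{proof}
Suppose $|s|>1$. Choose $0<\sigma<1$ with $|s|>\sigma^{-nj}$, and then $\rho>1$ with $\rho^p\sigma<1$. We will construct a divisor along which $s$ has a pole of order greater than $j$.

\emph{Step 1: coordinates.} Fix $0\ne\eta\in\omega_K$. Every $K^p$-linear map $K\to K^p$ has the form $a\mapsto(C(ab\eta)/\eta)^p$ for some $b\in K$, so it is bounded. Hence every $K^p$-subspace of $K$ is closed. By Lemma \ref{pbasis} there is a $p$-basis $x_1,\dots,x_n$ of $K$ such that, for every power $q$ of $p$,
\begin{equation}\label{orth}
g=\sum_{0\le\alpha_i<q}g_\alpha^qx^\alpha\quad\Longrightarrow\quad|g_\alpha^qx^\alpha|\le\rho^q|g|\ \text{ for all }\alpha.
\end{equation}
The $x_i$ form a separating transcendence basis. The form $\eta_x=\dlog x_1\wedge\dots\wedge\dlog x_n$ is fixed by $C$, so $|\eta_x|\le1$. Writing $s=u\,\eta_x^j$, we get
\begin{equation}\label{big}
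|u|\ge|s|>\sigma^{-nj}.
\end{equation}

\emph{Step 2: Taylor series.} Put $\tilde x_i=x_i(1+T_i)$. Let $\tau\colon K\to K[[T_1,\dots,T_n]]$ be the $k$-algebra homomorphism with $\tau(x_i)=\tilde x_i$ whose constant term is the identity. In the notation of \eqref{orth},
\[
\tau(g)\equiv\sum_\alpha g_\alpha^qx^\alpha(1+T)^\alpha\pmod{(T_1^q,\dots,T_n^q)}.
\]
For a multi-index $\beta\neq0$, take $q$ with $|\beta|<q\le p|\beta|$. We see that the coefficient of $T^\beta$ in $\tau(g)$ has absolute value at most $\rho^{p|\beta|}|g|$. So $\tau(g)$ converges for the Gauss norm $\|\sum a_\beta T^\beta\|=\max|a_\beta|\sigma^{|\beta|}$, and $\|\tau(g)-g\|<|g|$ for $g\ne0$.

\emph{Step 3: passing to a discrete valuation.} Write $K=k(x,y)$, and let $H\in k[X_1,\dots,X_n,Y]$ be irreducible with $H(x,y)=0$. Then $H_Y(x,y)\ne0$. Write $u=u_1(x,y)/u_2(x,y)$ with polynomials $u_1,u_2$. Let $y_d\in K[T]$ be the truncation of $\tau(y)$ at order $d$. The norms $\|y_d\|$ are bounded, and $\|H(\tilde x,y_d)\|\to0$. For $d\gg0$ we also have
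\begin{equation}\label{dom}
\|G(\tilde x,y_d)-G(x,y)\|<|G(x,y)|\qquad\text{for }G=H_Y,\ u_1,\ u_2.
\end{equation}

Fix a large $d$. The norms just listed involve the absolute values of only finitely many elements of $K$. Positive multiples of divisorial valuations are dense among the real valuations of $K/k$ for the topology of pointwise convergence \cite[Theorem 2.14]{BJ22}. So there is a discrete absolute value $|\cdot|'$, trivial on $k$, for which all these norms are arbitrarily close to the original ones. In particular, \eqref{big} and \eqref{dom} still hold. After raising $|\cdot|'$ to a power close to $1$, we may assume that some positive integer power of $\sigma$ lies in $|K^\times|'$.

Let $B$ be the completion of $K[T]$ for the Gauss norm $\|\cdot\|'$ of radius $\sigma$ attached to $|\cdot|'$. This norm is multiplicative and discrete. By \eqref{dom}, $H_Y(\tilde x,y_d)$ is a unit of $B$ of norm $|H_Y(x,y)|'$. If $d$ was chosen large enough, Newton's method gives $\tilde y\in B$ with $H(\tilde x,\tilde y)=0$, so close to $y_d$ that
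\[
\|u_i(\tilde x,\tilde y)\|'=|u_i(x,y)|',\qquad i=1,2.
\]
The $\tilde x_i$ are algebraically independent over $k$, so $(x,y)\mapsto(\tilde x,\tilde y)$ embeds $K$ in the fraction field of $B$. Let $|\cdot|''$ be the induced absolute value on $K$. It is discrete, and $|u|''=|u|'>\sigma^{-nj}$.

\emph{Step 4: the divisor.} The derivation $(1+T_i)\partial/\partial T_i$ of the fraction field of $B$ has operator norm at most $\sigma^{-1}$. It restricts to $x_i\,\partial/\partial x_i$ on the embedded copy of $K$. So for every $g\in K^\times$, the coordinates of $\dlog g$ in the basis $\dlog x_i$ have $|\cdot|''$-value at most $\sigma^{-1}$. By Lemma \ref{div}, $|\cdot|''$ comes from a prime divisor $E$ on a normal model of $K$.

At the generic point of $E$, the sheaf $\omega(E)$ has a generator of the form $\dlog g_1\wedge\dots\wedge\dlog g_n=v\,\eta_x$, and $|v|''\le\sigma^{-n}$. Since $s$ has log poles, $|u|''\le|v^j|''\le\sigma^{-nj}$. This contradicts Step 3.
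\end{proof}

\begin{proof}[Proof of Theorem \ref{cheap}]
Let $S\subseteq\bigoplus_{j\ge0}H^0(X^\circ,\omega^j)$ be the span of the values of all expressions. It is a graded algebra that contains $R$ and is stable under $C$. For homogeneous $a\ne0$ in $S$, let $\gamma(a)$ be the infimum of those $\delta$ for which $a$ is a linear combination of values of expressions of degree at most $\delta$. Put $|a|_0=\exp\gamma(a)$ and $|0|_0=0$. By Definition \ref{expr},
\[
|a+b|_0\le\max(|a|_0,|b|_0),\qquad|ab|_0\le|a|_0|b|_0,\qquad|Ca|_0^p\le|a|_0
\]
whenever the left sides are defined. We must show that $\lim_l|s^l|_0^{1/l}\le1$.

Suppose not. Lemma \ref{mult} gives a multiplicative seminorm $|\cdot|\le|\cdot|_0$ on $S$ with $|Ca|^p\le|a|$ and $|s|>1$. It is trivial on $k$. Since $c$ divides $s$, we have $|c|\ne0$. So the seminorm extends to $S[1/c]$, with the same properties.

The open set $U$ is affine and smooth. It is embedded by $R_1$, so Jacobians generate $\omega_U\otimes L^{n+1}$. As $R[1/c]=\bigoplus_{m\in\ZZ}H^0(U,L^m)$, it follows that
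\[
S[1/c]=\bigoplus_{j\in\ZZ}H^0(U,\omega_U^j).
\]
The functions of seminorm zero form a prime ideal $I\subset\OO(U)$. The sections of $\omega_U^j$ of seminorm zero are those of $I\omega_U^j$. In particular, $C(I\omega_U)\subseteq I\omega_U$.

We claim that $V(I)$ is a connected component of $U$. Otherwise there are a maximal ideal $\mathfrak m\supseteq I$ and an element $g\in I$ with non-zero germ at $\mathfrak m$. For $e\gg0$ we have $g\notin\mathfrak m^{[p^e]}$. Since $U$ is smooth, the pairing $(g,\eta)\mapsto C^e(g\eta)$ is perfect, so $C^e(g\eta)\notin\mathfrak m\omega_U$ for some $\eta$. This contradicts $C(I\omega_U)\subseteq I\omega_U$.

Thus $|\cdot|$ comes from an absolute value on the function field $K$ of a component of $X$ and a norm on $\omega_K$. These satisfy the hypothesis of Proposition \ref{val}. The form $s$ has log poles because $X^+$ is stable. Hence $|s|\le1$, a contradiction.
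\end{proof}

We next make the theorem uniform in a family.

\begin{corollary}\label{uniform}
Let $(f\colon X\to\M,L)$ be a weakly stable family over a reduced stack of finite type over $k$, and let $0<\e<1$. For every sufficiently divisible $M$ there is a finite set $\Sigma$ of admissible expressions, of weight $rM$ and degree at most $\e M$, with the following property. For each $t\in\M(k)$ there are an integer $m\le\e M$ and a non-zero-divisor $c\in R_m$ such that
\begin{equation}\label{span}
cR_{M-m}\ \subseteq\ \text{the span of the values of $\Sigma$ on $X_t$}.
\end{equation}
\end{corollary}

\begin{proof}
First fix one geometric fibre. Choose a non-zero-divisor $c_0\in R_{m_0}$, with $m_0\geq1$, that vanishes on the singular locus. Let $z_1,\dots,z_{h_1}$ be a basis of $R_1$, and fix an integer $b\ge m_0/\e$. Apply Theorem \ref{cheap} to the sections $c_0z_i^b$. Raise the resulting relations to the $P$-th power, where $P$ is the power of $p$ given by Lemma \ref{alg}(1). We obtain an $l$ such that each $(c_0z_i^b)^l$ is a linear combination of values of admissible expressions of degree at most $\e l/2$.

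Fix an integer $u\ge2h_1/\e$. Every monomial of degree $(u+h_1)bl$ in the $z_i$ is a product of $u$ factors of the form $z_i^{bl}$ and a monomial of degree $h_1bl$. Therefore $c_0^{ul}R_{(u+h_1)bl}$ lies in the span of values of admissible expressions of degree at most
\[
\e ul/2+h_1bl\le\e ubl.
\]
This gives \eqref{span} on our fibre, with $c=c_0^{ul}$, $m=ulm_0$ and $M=m+(u+h_1)bl$. Taking products of expressions, we may replace $M$ by any multiple.

To conclude, we may replace $\M$ by a smooth atlas. Apply the above to the geometric generic point of an irreducible closed subset $W$. The inclusion \eqref{span} amounts to finitely many linear relations among finitely many values. These are defined over a finite extension of $k(W)$. By Lemma \ref{alg}(2) they spread out over a variety dominating $W$, and after shrinking, $c$ remains a non-zero-divisor on the fibres. So the same $M$ and $\Sigma$ work on a dense open subset of $W$. Noetherian induction gives finitely many strata. We take a common multiple of the integers $M$ and the union of the corresponding sets $\Sigma$.
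\end{proof}

We use the Hilbert--Mumford criterion in the following form, which holds in every characteristic.

\begin{proposition}[{\cite[Section 2]{Kin94}}]\label{king}
Let a reductive group $G$ act linearly on a vector space $E$ over $k$, and let $\theta$ be a character of $G$. Call $x\in E$ \emph{stable} if $\langle\theta,\varrho\rangle>0$ for every non-trivial one-parameter subgroup $\varrho$ such that $\lim_{z\to0}\varrho(z)x$ exists. The stable points form an open subset $E^s$ with a quasi-projective geometric quotient $E^s/G$. A positive power of the equivariant line bundle defined by $\theta$ descends to an ample line bundle on $E^s/G$.
\end{proposition}

Here the invariant sections of the line bundle defined by $\theta$ are the functions $F$ with $F(gx)=\theta(g)F(x)$. We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
A power of the Frobenius of $\M$ factors through $\M_{\mathrm{red}}$. So a morphism $\M_{\mathrm{red}}\to Z$ extends to $\M$ after composition with a power of the relative Frobenius of $Z$. We may therefore assume that $\M$ is reduced.

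Let $\e>0$ be small. The constants implicit in $O(\e)$ below depend only on $h$ and $N$.

\emph{Step 1: the representation.} Take $M$ large and divisible by $(n+2)!$, with a set $\Sigma$ as in Corollary \ref{uniform}. Take $Q=p^e$ as in Lemma \ref{alg}(2), valid for all members of $\Sigma$. Put $W_m=k^{h(m)}$ and $G=\prod_{m=1}^{2M}\GL(W_m)$, and let
\[
E=\bigoplus_{a+b\le2M}\Hom(W_a\otimes W_b,W_{a+b})\ \oplus\ \bigoplus_{\Phi\in\Sigma}\Sym^{Q\deg\Phi}\big((W_1^{\oplus v(\Phi)})^\vee\big)\otimes W_M^{(Q)}.
\]
Here $a,b\geq1$, $v(\Phi)$ is the number of variables of $\Phi$, and $W_M^{(Q)}$ is the Frobenius twist. The bundles $V_m$, their multiplication maps, and the tensors of Lemma \ref{alg}(2) define a morphism $\M\to[E/G]$. The character $\det_m$ of the $m$-th factor pulls back to $\det V_m$.

\emph{Step 2: the character.} We write characters additively and allow rational coefficients. For a small rational $\delta>0$, put
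\begin{equation}\label{theta}
\theta=\frac{N(n+1)!}{(2M)^{n+1}}\,{\det}_{2M}-{\det}_1+\delta\sum_{m=1}^{2M}{\det}_m+\sum_{j=1}^{n+2}e_j\,{\det}_j,
\end{equation}
where the $e_j$ are chosen as follows. By \eqref{KM} we have $\det V_m=\sum_{j=1}^{n+2}a_j(m)\det V_j$, where the $a_j$ are the Lagrange interpolation polynomials of degree $n+1$. Likewise $\lambda=\sum_jb_j\det V_j$, with $b_j=\lim_m(n+1)!\,a_j(m)/m^{n+1}$. Set
\[
e_j=N\Big(b_j-\frac{(n+1)!\,a_j(2M)}{(2M)^{n+1}}\Big)-\delta\sum_{m=1}^{2M}a_j(m).
\]
Then $\theta$ pulls back to $\A_N$ in $\Pic(\M)\otimes\QQ$. Choosing first $M$ large and then $\delta$ small, we arrange that
\begin{equation}\label{small}
|e_j|\le\e\quad\text{for all }j,\qquad\delta\sum_{m=1}^{2M}m\,h(m)\le\e.
\end{equation}

\emph{Step 3: filtrations.} Let $x\in E$ be the point given by some $t\in\M(k)$ and identifications $R_m\simeq W_m$. Let $\varrho$ be a non-trivial one-parameter subgroup such that $\lim_{z\to0}\varrho(z)x$ exists. Let $w_m=\langle\det_m,\varrho\rangle$ be the sum of the $\varrho$-weights on $R_m$. For $a\in R_m$, let $\chi(a)$ be the least $\varrho$-weight occurring in $a$, with $\chi(0)=\infty$. If $\chi\ge\beta$ on a subspace of dimension $d$, then at least $d$ of the $\varrho$-weights are $\ge\beta$.

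Let $\nu\ge0$ be minimal such that all $\varrho$-weights on $R_1$ are $\ge-\nu$. Let $\mu\ge0$ be minimal such that all $\varrho$-weights on $R_j$ are $\le j\mu$, for $1\le j\le n+2$.

The multiplication tensors have a limit, and $R_1$ generates $R$. So in degrees at most $2M$,
\begin{equation}\label{multi}
\chi(ab)\ge\chi(a)+\chi(b),\qquad\text{and}\qquad\chi\ge-m\nu\ \text{ on }R_m.
\end{equation}
Now write the tensor of $\Phi\in\Sigma$ in eigenbases, and consider a coordinate of $R_M$ of $\varrho$-weight $\beta$. Its $Q$-th power is a polynomial of degree $Q\deg\Phi$ in the inputs. Each coefficient of this polynomial has $\varrho$-weight at most $Q\beta+Q\nu\deg\Phi$. As the limit exists, the polynomial is zero unless $\beta\ge-\nu\deg\Phi$. With $c$ and $m$ as in \eqref{span}, we conclude that
\begin{equation}\label{gain}
\chi\ge-\e M\nu\quad\text{on }cR_{M-m}.
\end{equation}

\emph{Step 4: stability.} If $\mu=\nu=0$, then all $\varrho$-weights are non-negative, and they vanish on $R_1,\dots,R_{n+2}$. Since $\varrho$ is non-trivial and $\delta>0$, we get $\langle\theta,\varrho\rangle>0$.

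Otherwise, rescale the weights so that $\max(\mu,\nu)=1$. We make three observations about the $\varrho$-weights on $R_{2M}$.

(a) All of them are $\ge-2M$, by \eqref{multi}.

(b) All but $O(\e)M^n$ of them are $\ge-2\e M$. Indeed, \eqref{multi} and \eqref{gain} give $\chi\ge-2\e M$ on $c^2R_{2M-2m}$. This subspace has codimension $h(2M)-h(2M-2m)=O(\e)M^n$.

(c) If $\mu>0$, at least $(M-m)^n/n!$ of them are $\ge(\mu-\e)M$. Indeed, choose $j\le n+2$ and $s\in R_j$ with $\chi(s)=j\mu$. Then $\chi\ge(\mu-\e)M$ on $s^{M/j}cR_{M-m}$. As $X_t$ is reduced, $sc$ is non-zero on some component. The image of $R_{M-m}$ on that component has dimension at least $\binom{M-m+n}{n}$, by Noether normalization.

Together these give $w_{2M}\ge(\mu/n!-O(\e))M^{n+1}$. So the first term of \eqref{theta} contributes at least
\[
\frac{N(n+1)}{2^{n+1}}\,\mu-O(\e)\ \ge\ (h(1)+1)\mu-O(\e).
\]
The second term contributes $-w_1\ge\nu-h(1)\mu$. We have $w_m\ge-m\,h(m)$ for all $m$, and $|w_j|\le j\,h(j)$ for $j\le n+2$. So by \eqref{small} the last two terms contribute at least $-O(\e)$. Altogether
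\[
\langle\theta,\varrho\rangle\ge\mu+\nu-O(\e)\ge1-O(\e),
\]
which is positive if $\e$ was chosen small enough.

Thus $\M$ maps to $[E^s/G]$, and we let $\varphi$ be the induced morphism to $Z=E^s/G$. Assertion (1) follows from Step 2 and Proposition \ref{king}. If $\varphi(t)=\varphi(t')$, then the corresponding points of $E$ lie in the same orbit. The map $R_1\otimes R_1\to R_2$ determines $X_t$, since $R$ has quadratic relations. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{qp}]
The morphism $\varphi$ factors through the coarse space $\mathrm M$. The morphism $\mathrm M\to Z$ is separated and of finite type, and it is quasi-finite by Theorem \ref{main}(2). By Zariski's main theorem it is quasi-affine. So $\mathrm M$ is a scheme, and ample line bundles on $Z$ pull back to ample line bundles on $\mathrm M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{proj}]
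Over a field, this follows from Corollary \ref{qp}. Suppose the base is $\Spec\Lambda$ with $\Lambda$ finitely generated. \'Etale locally on the coarse space $\mathrm M$, the stack is the quotient of an affine scheme by a finite flat groupoid \cite{KeM97}. Taking norms of local trivializations shows that a power of $\A_N$ descends to a line bundle $\A$ on $\mathrm M$.

Every closed point of $\Spec\Lambda$ has finite residue field. Over such a point, the coarse space of the geometric fibre of $\M$ is finite and surjective over the geometric fibre of $\mathrm M$. Both are proper, so $\A$ is ample on this fibre of $\mathrm M$ by Corollary \ref{qp}. Hence $\A$ is relatively ample over a neighbourhood of each closed point, and these neighbourhoods cover $\Spec\Lambda$.
\end{proof}

It remains to construct the examples. They are obtained by pinching a fixed divisor along a varying foliation. In characteristic two this creates only nodes, and the choice of foliation does not affect the volume.

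\begin{proof}[Proof of Theorem \ref{two}]
Let $D\subset Y=\PP^3$ be a smooth quintic. Then $(Y,D)$ is log canonical and $\omega_Y(D)\simeq\OO_Y(1)$. Let $F\colon Y\to Y'\simeq\PP^3$ be the relative Frobenius, and let $D'=F(D)$. A form $g$ of degree $2a$ has a well-defined differential $dg\in H^0(D,\Omega^1_D(2a))$, because the transition functions of $\OO(2a)$ are squares.

We first find a pencil $g_t=t_0g_0+t_1g_1$ such that every $dg_t$ has only finitely many zeros. Fix three hyperplane sections of $D$ with no common point. If $dg$ vanishes on a curve, then it vanishes at two distinct points of their union. Forms of degree $2a\ge4$ separate first-order jets at two points, so this imposes four linear conditions on $g$. The pair of points moves in a two-dimensional family. The bad forms therefore lie in a subset of codimension at least two, and a general pencil avoids it.

On $D'\times\PP^1$ consider the map
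\[
(1,g_t)\colon\ \OO\oplus\OO(-a,-1)\longrightarrow F_*\OO_{D\times\PP^1}.
\]
Its image is a subalgebra. On each fibre over $\PP^1$ it is the inclusion of a subbundle away from the zeros of $dg_t$. So its cokernel $\mathcal Q$ is flat over $\PP^1$, and each $\mathcal Q_t$ is torsion-free on $D'$. Define $X$, finite over $Y'\times\PP^1$, by the exact sequence
\begin{equation}\label{pinch}
0\longrightarrow\OO_X\longrightarrow F_*\OO_{Y\times\PP^1}\longrightarrow\mathcal Q\longrightarrow0.
\end{equation}
Then $f\colon X\to\PP^1$ is flat, and \eqref{pinch} remains exact on fibres. Each $X_t$ has normalization $Y$. It is $S_2$, because $\mathcal Q_t$ is pure of codimension one in $Y'$.

The local ring of $X_t$ at the generic point of $D$ consists of the elements of $\OO_{Y,D}$ whose residue lies in the subfield $\kappa_t\subset k(D)$ generated by the squares and a dehomogenization of $g_t$. This subfield has index two. Let $y$ be a uniformizer, and let $u$ lift an element of $k(D)\smallsetminus\kappa_t$. The maximal ideal is generated by $y$ and $z=uy$, with the relation $z^2=u^2y^2$. The residue of $u^2$ is not a square in $\kappa_t$. So this is a node in the sense of \cite[1.41]{Kol13}, and the conductor is $D$.

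Let $L$ be the pullback of $\OO_{Y'}(1)$ to $X$. It is locally generated by the square of any local generator of $\omega_Y(D)$. At the node, a generator of $\omega_{X_t}$ also generates $\omega_Y(D)$. Hence $L_t$ and $\omega_{X_t}^{[2]}$ agree in codimension one, and thus everywhere. The same argument gives $L=\omega^{[2]}_{X/\PP^1}$. So $X_t$ is stable, and $K_{X_t}^3=(K_Y+D)^3=1$. By \eqref{pinch} and Riemann--Roch on $D$,
\[
\chi(\OO_{X_t})=1-\chi(\mathcal Q_t)=1+\chi(\OO_D(-a))=6+\tfrac52a(a+1).
\]
This proves (1). It also proves unboundedness, since $\chi(\OO)$ takes finitely many values in a family of finite type.

An isomorphism $X_t\simeq X_{t'}$ induces an automorphism of $(Y,D)$ that carries $\kappa_t$ to $\kappa_{t'}$. The automorphism group of $(Y,D)$ is finite, as it embeds in that of the surface of general type $D$. We have $dg_0\wedge dg_1\ne0$, since otherwise every point of $D$ would be a zero of some $dg_t$. So the fields $\kappa_t$ are pairwise distinct, and (2) follows.

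Finally, twist \eqref{pinch} by $\OO_{Y'}(m)$ with $m\gg0$ and push forward to $\PP^1$. The middle term becomes a trivial bundle, and therefore
\[
\deg f_*L^m=-\deg f_*\mathcal Q(m)=-h^0(D,\OO_D(m-a))<0.
\]
This is a polynomial of degree two in $m$, so $\deg\lambda=\deg\lambda_4=0$ by \eqref{KM}. This proves (3).
\end{proof}

\appendix

\section{Lemmas}

We prove here the four lemmas used in Section 3. A \emph{seminorm} on a graded ring is a non-negative function on homogeneous elements that is submultiplicative, is ultrametric on each graded piece, and satisfies $|0|=0$ and $|1|\le1$. On the algebra $S$ from the proof of Theorem \ref{cheap}, call a seminorm \emph{compatible} if $|Ca|^p\le|a|$ for every $a$ of weight $\equiv1\pmod p$.

The first lemma combines two known arguments: the extension of Frobenius splittings to the normalization through the conductor \cite[1.2.E]{BK05}, and Berkovich's proof that the spectrum of a Banach ring is non-empty \cite[1.2.1]{Ber90}.

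\begin{lemma}\label{mult}
Let $|\cdot|_0$ be a compatible seminorm on $S$, and put $|a|_1=\lim_l|a^l|_0^{1/l}$. If $|s|_1>0$, then there is a compatible multiplicative seminorm $|\cdot|\le|\cdot|_0$ with $|s|=|s|_1$.
\end{lemma}

\begin{proof}
The spectral radius $|\cdot|_1$ is a power-multiplicative seminorm. We check that it is compatible. Let $a$ have weight $\equiv1\pmod p$, let $\beta>|a|_1$, and put
\[
\|b\|=\sup_{l\ge0}|ba^l|_0/\beta^l<\infty.
\]
Then $|b|_0\le\|b\|$, $\|bb'\|\le|b'|_0\|b\|$ and $\|ab\|\le\beta\|b\|$. The identity $a^lC(b)=C(ba^{pl})$ gives $\|Cb\|^p\le\|b\|$ whenever $Cb$ is defined. Hence, for every homogeneous $b$,
\[
\|b\,C(a)\|^p=\|C(b^pa)\|^p\le\|b^pa\|\le\beta\|b\|^p.
\]
By induction, $|C(a)^l|_0\le\beta^{l/p}\|1\|$. So $|Ca|_1^p\le\beta$, as required.

If $|\cdot|$ is compatible and power-multiplicative and $|g|>0$, define
\[
|a|_g=\lim_l|ag^l|/|g|^l.
\]
The sequence is non-increasing. The limit is a power-multiplicative seminorm with $|\cdot|_g\le|\cdot|$, $|1|_g=1$ and $|ga|_g=|g|\,|a|_g$. It is compatible, because $g^lC(a)=C(ag^{pl})$.

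Consider the compatible power-multiplicative seminorms $|\cdot|\le|\cdot|_1$ with $|1|=1$ and $|sa|=|s|_1|a|$ for all $a$. This set is non-empty, by the construction applied to $|\cdot|_1$ and $g=s$. It is closed under infima of chains, so it has a minimal element $|\cdot|$. For $|g|>0$, the seminorm $|\cdot|_g$ lies in the same set and therefore equals $|\cdot|$. Thus $|ga|=|g||a|$ for all $a$. This also holds when $|g|=0$.
\end{proof}

\begin{lemma}\label{pbasis}
Let $K$ be a non-archimedean valued field of characteristic $p$ with $[K:K^p]=p^n$, in which every $K^p$-subspace is closed. For every $\rho>1$ there is a $p$-basis of $K$ satisfying \eqref{orth}.
\end{lemma}

\begin{proof}
Put $\rho_0=\rho^{1/(n(p-1))}$, and choose a tower $K^p=K_0\subset\dots\subset K_n=K$ of extensions of degree $p$. Since $K_{i-1}$ is closed, there is $x_i\in K_i\smallsetminus K_{i-1}$ with $|x_i|\le\rho_0|x_i-b|$ for all $b\in K_{i-1}$.

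Embed $K_i$ in an algebraic closure of the completion $\widehat K_{i-1}$. The embedding is isometric, since $K_i^p\subseteq K_{i-1}$. Let $\xi$ have degree less than $p$ over $\widehat K_{i-1}$. Automorphisms over $\widehat K_{i-1}$ are isometries and fix $x_i$. So the mean $b\in\widehat K_{i-1}$ of the conjugates of $\xi$ satisfies $|x_i-b|\le|x_i-\xi|$. It follows that
\[
\max(|x_i|,|\xi|)\le\rho_0|x_i-\xi|.
\]
Factoring a polynomial of degree less than $p$ into linear factors, we obtain
\[
\max_{j<p}|a_jx_i^j|\le\rho_0^{p-1}\Big|\sum_{j<p}a_jx_i^j\Big|\qquad\text{for }a_j\in K_{i-1}.
\]
Descending the tower gives $|g_\alpha^px^\alpha|\le\rho|g|$ for $g=\sum_{0\le\alpha_i<p}g_\alpha^px^\alpha$. Expanding the $g_\alpha$ repeatedly, we get \eqref{orth} with the constant $\rho^{1+p+\dots+q/p}\le\rho^q$.
\end{proof}

\begin{lemma}\label{div}
Let $K$ be a function field of dimension $n$ over $k$, and let $\OO\supset k$ be a discrete valuation ring with fraction field $K$. Let $\Gamma\subseteq\Omega^1_{K/k}$ be the $\OO$-module generated by all $\dlog g$. If $\Gamma$ lies in a finitely generated $\OO$-module, then $\OO$ is the local ring of a prime divisor on a normal model of $K$.
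\end{lemma}

\begin{proof}
The module $\Gamma$ is free of rank $n$. Let $\pi$ be a uniformizer and $\kappa$ the residue field. For $0\ne g\in\OO$ we have $dg=g\dlog g$. So $d$ maps $\OO$ into $\Gamma$ and $\pi\OO$ into $\pi\Gamma$, and it induces a $k$-derivation $\kappa\to\Gamma/\pi\Gamma$. The image of this derivation and $\dlog\pi$ together span $\Gamma/\pi\Gamma$. As $k$ is perfect,
\[
n-1\le\dim_\kappa\Omega^1_{\kappa/k}\le\operatorname{trdeg}_k\kappa.
\]
By Zariski's theorem \cite[Lemma 2.22]{Kol13}, a discrete valuation whose residue field has transcendence degree $n-1$ is divisorial.
\end{proof}

\begin{lemma}\label{alg}
Let $(f\colon X\to\M,L)$ be a weakly stable family over a reduced stack of finite type over $k$.

$(1)$ There is a power $P$ of $p$ such that $\Phi^P$ is admissible for every expression $\Phi$ whose weight is divisible by $r$.

$(2)$ Let $\Phi$ be admissible of weight $rM$, with $M\geq1$, in $v$ variables. For every large $Q=p^e$, the $Q$-th powers of the coordinates of its values are given by a section of
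\[
\Sym^{Q\deg\Phi}\big((V_1^{\oplus v})^\vee\big)\otimes F^{e*}V_M,
\]
where $F$ is the absolute Frobenius of $\M$.
\end{lemma}

\begin{proof}
(1) We claim that all values of expressions lie in $\bigoplus_jH^0(X_t^+,\omega^{[j]})$. Jacobians do, because they are regular on the smooth locus of the normalization, whose canonical sheaf is contained in $\omega_{X_t^+}$. The operator $C$ preserves this algebra: on the Gorenstein locus it is a twist of the trace of Frobenius, and sections extend over the complement by the $S_2$ property.

So it suffices to find $P$ with $\OO_{X_t^+}^P\subseteq\OO_{X_t}$ for all geometric points $t$. Such a $P$ exists for each $t$, since $X_t^+\to X_t$ is a finite universal homeomorphism. At a geometric generic point of a closed subset of an atlas, the $S_2$-hull and this inclusion spread out after a generically finite base change. Noetherian induction gives a uniform $P$.

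(2) Let $\Spec A_0$ be an affine smooth chart of $\M$ over which $V_1$ and $V_M$ are trivial. Shrinking it, we may choose a section $g$ of some $L^l$, $l\geq1$, that vanishes on $X\smallsetminus X^\circ$ and is a non-zero-divisor on every fibre. Let $A$ be the polynomial ring over $A_0$ that parametrizes $v$-tuples in $V_1$, and let $A_\infty$ be its perfection.

Evaluating $\Phi$ on the tautological tuple gives a section $\zeta$ of $L^M$ on $X^\circ_{A_\infty}$. Its formation commutes with passage to geometric fibres. After replacing $g$ by a power, $g\zeta$ extends to an element of $V_{M+l}\otimes A_\infty$. The map $g\colon V_M\to V_{M+l}$ is injective on fibres, so its cokernel is locally free. By admissibility, the image of $g\zeta$ in this cokernel vanishes at every geometric point. Since $A_\infty$ is reduced, the image is zero. Thus $\zeta\in V_M\otimes A_\infty$.

For large $Q$, the $Q$-th powers of the coordinates of $\zeta$ lie in $A$. They are homogeneous of degree $Q\deg\Phi$ in the inputs. Finitely many charts cover $\M$, so one $Q$ works for all of them. The resulting local sections are determined by their values at geometric points, so they glue.
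\end{proof}

\end{document}
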